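# The Gauss circle problem for almost every convex body

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E_B(R)$ be the error in counting integer points in the dilate $RB$ of a smooth convex body $B\subset\mathbb R^n$ of positive curvature. We prove that $E_B(R)=O(R^{(n-1)/2+\varepsilon})$ for almost every $B$, in every dimension $n\ge2$. In the plane this is the exponent $1/2$ of Hardy's conjecture. We also determine the exact maximal order of $E_B$ for almost every $B$. It is $R^{(n-1)/2}(\log R)^{(n-1)/(2n)}$, with an explicit constant that depends on $B$ only through its affine surface area.

## 1. Introduction

Fix $n\ge 2$. A *body* is a compact convex set $B\subset\mathbb R^n$ with $0$ in its interior and with $C^\infty$ boundary of positive Gauss curvature $\kappa$. Put
$$E_B(R)=\#(\mathbb Z^n\cap RB)-R^n\operatorname{vol}B .$$
The best power bound one can hope for is
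$$E_B(R)\ll_\varepsilon R^{(n-1)/2+\varepsilon}\qquad\text{for every }\varepsilon>0. \tag{1}$$
For the disc this is Hardy's conjecture. It is conjectured for every body when $n=2$ [ISS] and when $n=3$ (see [Schl]). In higher dimensions it fails for the ball, but it is expected generically. For ellipsoids this expectation goes back to Götze; see [Kel, SS]. As far as I know, no body in any dimension was known to satisfy (1).

### Previous results

* **The plane.** Huxley [Hu] obtained the exponent $131/208=0.6298\ldots$ for every body. For the disc, the record is $209/335=0.6238\ldots$, due to Cen, Gao, Zhang and Zhang [CGZZ].
* **Higher dimensions.** The best general bounds are due to Guo [Gu], and their exponents exceed $n-2$. For the ball in $\mathbb R^3$, Heath-Brown's exponent $21/16$ was recently improved by Bellotti and Kerr [BK].
* **Generic bodies.** Schmidt [Schm] proved $E_B(R)\ll R^{n/2+\varepsilon}$ for almost every linear image of a given body.
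* **Averages.** The exponent $(n-1)/2$ is known in mean square over translations (Kendall and Hlawka; see [Schl]) and over compact families of ellipsoids [Ho, Kel]. For almost every ellipsoid it is also known along sparse sequences of radii [Kel].
* **Lower bounds.** Extending a theorem of Hardy, Nowak [N1, N2] proved $E_B(R)=\Omega\big(R^{(n-1)/2}(\log R)^{(n-1)/(2n)}\big)$. See also the survey [IKKN].

### New results

Identify a body with its support function $h(\xi)=\max_{x\in B}x\cdot\xi$. Support functions of bodies form an open set $\mathcal H\subset C^\infty(S^{n-1})$.

Let $(Y_{\ell j})_j$ be a real orthonormal basis of the spherical harmonics of degree $\ell$, for the uniform probability measure. Fix any $h_0\in C^\infty(S^{n-1})$, and numbers $\sigma_\ell\ge0$ that decay faster than every power of $\ell$. With independent standard Gaussians $g_{\ell j}$, put
$$h=h_0+\sum_{\ell\ge0}\sigma_\ell\sum_j g_{\ell j}Y_{\ell j}. \tag{2}$$
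This function is almost surely smooth. We extend $h$ and the $Y_{\ell j}$ to $\mathbb R^n\setminus\{0\}$ by homogeneity of degree one.

"For almost every body" means almost surely on the event $h\in\mathcal H$. This event has positive probability whenever $h_0\in\mathcal H$.

Let $\operatorname{as}(B)=\int_{\partial B}\kappa^{1/(n+1)}$ be the affine surface area. Define
$$f(\phi)=\frac1\pi\sum_{j\ge1}\frac{\cos\big(2\pi j\phi-\frac{(n+1)\pi}4\big)}{j^{(n+1)/2}},\qquad \Gamma(t)=\log\int_0^1e^{tf(\phi)}\,d\phi,$$
$$I_n^\pm=\int_0^\infty\Gamma\big(\pm x^{-(n+1)/2}\big)\,x^{n-1}\,dx .$$
Since $0<\Gamma(t)\ll\min(|t|,t^2)$ for $t\neq0$, we have $0<I_n^\pm<\infty$.

**Theorem 1 (logarithm law).** *There is $\gamma=\gamma(n)>0$ with the following property. If $\sigma_\ell\gg\exp(-\ell^\gamma)$, then for almost every body and for both signs,*
$$\limsup_{R\to\infty}\frac{\pm E_B(R)}{R^{(n-1)/2}(\log R)^{(n-1)/(2n)}}=\frac{2n}{n-1}\left(\frac{(n-1)\,I_n^\pm\operatorname{as}(B)}{(n+1)\,\zeta(n)}\right)^{\frac{n+1}{2n}}.$$

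One admissible choice is $\sigma_\ell=\exp(-\log^2(\ell+1))$. Since $h_0$ is arbitrary, every translate of the exceptional set is null for one fixed probability measure. The exceptional set is therefore Haar null in $C^\infty(S^{n-1})$.

In the plane, the true order for almost every body is thus $R^{1/2}(\log R)^{1/4}$. In no dimension can the order of Nowak's lower bound be improved for the class of all bodies.

The upper bound holds under much weaker assumptions.

**Theorem 2.** *There is $C=C(n)$ such that the following hold for almost every body.*

1. *If $d\geq 1$ and $\sigma_0,\dots,\sigma_d>0$, then $E_B(R)\ll R^{(n-1)/2+C/d}$. In particular, (1) holds if all $\sigma_\ell$ are positive.*
2. *If $\sigma_\ell\gg e^{-\lambda\ell}$ for some $\lambda>0$, then $E_B(R)\ll R^{(n-1)/2}(\log R)^C$.*

Part 1 applies to Lebesgue-almost every body whose support function is a spherical polynomial of degree at most $d$. Part 2 gives real-analytic bodies satisfying (1).

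These are almost-everywhere statements. They do not decide (1) for a prescribed body such as the disc, or for generic ellipsoids.

### Method

We follow the scheme that Kim and Skenderi [KS], building on Schmidt, use for generic lattices. One expands a moment as a sum over tuples of lattice vectors, and a mean value formula isolates the degenerate tuples. Dyadic chaining and Borel–Cantelli then give a bound for all radii. Sharp tail estimates give a logarithm law.

For random lattices, Rogers's formula supplies only moments of order less than $n$, an obstacle noted in [KS]. We randomize the body instead, which makes every moment available.

Tuples with clustered directions are hard to count, and we avoid them with the broad–narrow decomposition of Bourgain and Guth [BG]. Separated tuples are counted by polynomial interpolation, as in Prony's method. The random series in Section 5 is the model of Heath-Brown and Bleher [Bl]. Its use to predict maximal orders appears in [La].

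We write $e(t)=e^{2\pi it}$ and $V_K=\{v\in\mathbb Z^n:K/2\le|v|\le2K\}$.

## 2. The mean value estimate

Put $\sigma(y)=\min(1,\min_{\ell\le y}\sigma_\ell)$. A *test function of degree $d$* is a real function on $\mathbb R^n\setminus\{0\}$, homogeneous of degree one, whose restriction to the sphere is a polynomial of degree at most $d$ and has modulus at most $1$.

**Lemma 3.** *For a test function $H$ of degree $d$, real numbers $c_i$ and nonzero vectors $v_i$,*
$$\Big|\mathbb E\,e\Big(\sum c_ih(v_i)\Big)\Big|\le\exp\Big(-2\pi^2\sigma(d)^2\Big|\sum c_iH(v_i)\Big|^2\Big).$$

*Proof.* The variable $\sum c_ih(v_i)$ is Gaussian with variance
$$s^2=\sum_{\ell,j}\sigma_\ell^2\Big(\sum_ic_iY_{\ell j}(v_i)\Big)^2,$$
so the left side equals $\exp(-2\pi^2s^2)$. Write $H=\sum_{\ell\le d}\sum_j\alpha_{\ell j}Y_{\ell j}$, where $\sum\alpha_{\ell j}^2\le1$. Cauchy–Schwarz gives $\sigma(d)\,|\sum c_iH(v_i)|\le s$. ∎

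## 3. Large values of the exponential sum

The next proposition is the main estimate. Its failure probability is small enough for a union bound over all radii.

**Proposition 4.** *There are $\eta\in(0,\frac12)$, $A\ge2$ and $R_*$, depending only on $n$, with the following property. Suppose that*
$$R\ge R_*,\qquad(\log R)^A\le K\le R^{4(n-1)/7},\qquad \sigma\Big(\frac{A\log R}{\log K}\Big)\ge R^{-\eta}. \tag{3}$$
*Then, for all deterministic coefficients with $|a_v|\le1$,*
$$\mathbb P\Big(\Big|\sum_{v\in V_K}a_v\,e(Rh(v))\Big|>K^{(n+1)/2-\eta}\Big)\le K^{-1}R^{-1-\eta}.$$

### 3.1. Separated vectors are determined by their moments

Let $\mathcal C=\{v\ne0:v_n=\max_i|v_i|\}$. Fix integers $q,L\ge2$ and numbers $0<\rho\le1$ and $|z|\le1$. For $v\in\mathcal C$ put
$$u(v)=\frac{(v_1,\dots,v_{n-1})}{v_n}\in[-1,1]^{n-1},\qquad x(v)=\frac{u_1(v)-z}\rho,\qquad w(v)=\frac{v_n^{2q-1}}{|v|^{2q-2}}.$$
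Let $\mathcal F$ consist of the functions
$$wx^j\quad(0\le j<2q),\qquad\qquad wu_lx^j\quad(2\le l\le n-1,\ 0\le j<q).$$
Write $j(F)$ for the exponent of $x$ in $F\in\mathcal F$. On the sphere, $(\rho/2)^{j(F)}F$ equals
$$v_n^{2q-1-j}\Big(\frac{v_1-zv_n}2\Big)^j\qquad\text{or}\qquad v_n^{2q-2-j}\,v_l\Big(\frac{v_1-zv_n}2\Big)^j.$$
Hence $(\rho/2)^{j(F)}F$ is the restriction to $\mathcal C$ of a test function of degree $2q-1$.

**Lemma 5.** *Let $U_1,\dots,U_q\subset[-1,1]$ be at mutual distance at least $2/L$. Let $v^{i},\tilde v^{i}\in\mathcal C$ satisfy $x(v^i),x(\tilde v^i)\in U_i$, and put*
$$D=\max_{F\in\mathcal F}\Big|\sum_{i=1}^q\big(F(v^i)-F(\tilde v^i)\big)\Big|.$$
*Then $\max_i|v^i-\tilde v^i|\le L^{C_1q}D$, where $C_1$ depends only on $n$.*

*Proof.* Let $\lesssim$ denote inequality up to a factor $L^{O_n(q)}$. Write $x_i,w_i,u^i$ for the values of $x,w,u$ at $v^i$, and use tildes for the values at $\tilde v^i$.

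Let $P$ be a product of at most $2q-1$ factors $x-y$ with $|y|\le1$. The sum of the moduli of its coefficients is $\lesssim1$, and $|P|,|P'|\lesssim1$ on $[-1,1]$. Thus
$$\Big|\sum_k\big(w_kP(x_k)-\tilde w_kP(\tilde x_k)\big)\Big|\lesssim D.$$
The polynomial $\Pi_i(x)=\prod_{k\ne i}(x-x_k)(x-\tilde x_k)$ has modulus at least $(2/L)^{2q-2}$ on $U_i$. Taking first $P=(x-\tilde x_i)\Pi_i$ and then $P=\Pi_i$, we get
$$w_i|x_i-\tilde x_i|\lesssim D,\qquad|w_i-\tilde w_i|\lesssim D. \tag{4}$$

Now let $l\ge2$ and $P=\prod_{k\ne i}(x-x_k)$. Then
$$\Big|\sum_k\big(w_ku^k_lP(x_k)-\tilde w_k\tilde u^k_lP(\tilde x_k)\big)\Big|\lesssim D.$$
By (4), replacing each $\tilde w_kP(\tilde x_k)$ by $w_kP(x_k)$ costs $\lesssim D$. After this replacement only the term $k=i$ survives, so $w_i|u^i_l-\tilde u^i_l|\lesssim D$. The same holds for $l=1$, by (4) and $\rho\le1$.

Finally, $v=w\,\Phi(u)$ with $\Phi(u)=(1+|u|^2)^{q-1}(u,1)$. Both $\Phi$ and its first derivatives are $\lesssim1$ on $[-1,1]^{n-1}$. Therefore
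$$|v^i-\tilde v^i|\lesssim w_i|u^i-\tilde u^i|+|w_i-\tilde w_i|\lesssim D.\qquad∎$$

### 3.2. Choosing the moment

With $y_+=\max(y,0)$, put
$$\mathcal L(q,\beta,r)=\sum_{j=0}^{2q-1}(j\beta-r)_++(n-2)\sum_{j=0}^{q-1}(j\beta-r)_+ .$$

**Lemma 6.** *There is $c=c(n)\in(0,\frac1{10}]$ such that, for all $0\le\beta\le\frac12$ and $r\ge\frac7{4(n-1)}$, some integer $q$ with $2\le q\le r/c$ satisfies*
$$(q-1)\big(1+(n-1)\beta\big)-\mathcal L\big(q,\beta,(1-c)r\big)\ge(1+c)r. \tag{5}$$

*Proof.* Both requirements persist when $c$ is decreased.

Suppose first that $r\ge100$, and take $c=1/10$. Choose $q=\lfloor3r/2\rfloor$ if $\beta\le1/4$, and $q=\lfloor9r/10\rfloor$ otherwise. Then $2q\beta\le0.9r$, so the $\mathcal L$ term vanishes. The left side of (5) is at least $1.5r-2$ in the first case and $1.25(0.9r-2)$ in the second. Both are at least $1.1r$.

The remaining pairs $(\beta,r)$ lie in a compact set. By continuity it suffices to find, for each pair, an integer $q\ge2$ with
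$$G:=(q-1)\big(1+(n-1)\beta\big)-r-\mathcal L(q,\beta,r)>0.$$
If $\beta=0$, take $q>r+1$. Otherwise put $t=r/\beta\ge2r$. When $q\le t+1$, the second sum in $\mathcal L$ vanishes, and $1\ge2\beta$ gives
$$G/\beta\ge(n+1)(q-1)-t-\sum_{j<2q}(j-t)_+ .$$

* If $t\ge4$, take $q=\lfloor t/2\rfloor+1$. Then $G/\beta\ge3(q-1)-\max(t,2q-1)>q-3\ge0$.
* If $t<4$ and $n=2$, then $t\ge7/2$. Taking $q=3$ gives $G/\beta\ge t-3>0$.
* If $2\le t<4$ and $n\ge3$, taking $q=2$ gives $G/\beta\ge4-\max(t,3)>0$.
* If $t<2$ and $n\ge3$, take $q=2$. Directly, $G=1-5\beta+r+(n-1)\min(\beta,r)$. For $r\le\beta$ this is at least $nr-3/2>0$. For $r>\beta$ it exceeds $1-2\beta\ge0$. ∎

### 3.3. Proof of Proposition 4

Write $R=K^r$, so that $r\ge7/(4(n-1))$. We choose a large integer $J$, then $A$, then $R_*$, all in terms of $n$. By (3), enlarging $R_*$ makes $K$ as large as we please. Put
$$\varepsilon=\frac1{2J},\qquad\eta=\frac\varepsilon2,\qquad L=\lceil K^\varepsilon\rceil .$$

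Split $V_K$ into $2n$ parts according to the position and sign of a largest coordinate. The argument is the same for each part, so assume $a_v=0$ outside $\mathcal C$.

For $0\le k\le J+1$, partition $[-1,1]^{n-1}$ into nested cubes of side $2L^{-k}$, called cubes of *level* $k$. Each cube of level at most $J$ has $L^{n-1}$ children. Put
$$S_\tau=\sum_{v\in V_K\cap\mathcal C,\ u(v)\in\tau}a_v\,e(Rh(v)).$$
At level $k$, the number of terms in this sum is
$$\ll K(1+KL^{-k})^{n-1}\ll K^{n-(n-1)k\varepsilon}. \tag{6}$$

For a level $k\le J$, put $\beta=k\varepsilon\le1/2$ and $\rho=L^{-k}$. Let $q=q_k$ be given by Lemma 6, and abbreviate $\mathcal L=\mathcal L(q,\beta,(1-c)r)$. Call children $\tau_1,\dots,\tau_q$ of a level-$k$ cube $\tau$ *separated* if their projections to some coordinate axis are at mutual distance at least $2\rho/L$.

**Step 1: a moment bound.** We claim that separated children satisfy
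$$\mathbb E\prod_{i=1}^q|S_{\tau_i}|^2\le K^{q(n-(n-1)\beta)+\mathcal L}. \tag{7}$$

We may assume that the axis is the first. Apply §3.1 with $z$ equal to the first coordinate of the centre of $\tau$. Let $\mathcal T$ be the set of tuples $\mathbf v=(v^1,\dots,v^q)$ with $v^i\in V_K\cap\mathcal C$ and $u(v^i)\in\tau_i$. By (6) at level $k+1$,
$$|\mathcal T|\le\tfrac12K^{q(n-(n-1)\beta)}\le R^{n/c}.$$
Write $F(\mathbf v)=\sum_iF(v^i)$, and likewise $h(\mathbf v)$. The left side of (7) is at most
$$\sum_{\mathbf v,\tilde{\mathbf v}\in\mathcal T}\big|\mathbb E\,e\big(Rh(\mathbf v)-Rh(\tilde{\mathbf v})\big)\big|.$$

Put $s_j=(2/\rho)^jR^{2\varepsilon-1}$. Call a pair *resonant* if $|F(\mathbf v)-F(\tilde{\mathbf v})|\le s_{j(F)}$ for all $F\in\mathcal F$. If $A\ge2/c$, then (3) gives $\sigma(2q-1)\ge R^{-\varepsilon}$. By Lemma 3, each nonresonant pair contributes at most $\exp(-R^{2\varepsilon})$. Together they contribute at most $1$.

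By Lemma 5, the points $(F(\mathbf v))_{F\in\mathcal F}$, for $\mathbf v\in\mathcal T$, are $L^{-C_1q}$-separated in the maximum norm. So each $\tilde{\mathbf v}$ is resonant with at most
$$\prod_{F\in\mathcal F}\max\big(1,\,4s_{j(F)}L^{C_1q}\big)$$
tuples. For large $K$ we have $2/\rho\le K^{\beta+\varepsilon}$ and $L\le K^{2\varepsilon}$. Since $j<2q\le2r/c$, it follows that
$$4s_jL^{C_1q}\le K^{j\beta-r+C_2\varepsilon r},$$
where $C_2$ depends on $n$ but not on $J$. Choose $J$ so that $C_2\varepsilon\le c$ and $6n\varepsilon\le c^2$. The product is then at most $K^{\mathcal L}$. The moment is at most $1+|\mathcal T|K^{\mathcal L}$, which proves (7).

**Step 2: broad cubes are unlikely.** Put $\mu=K^{(n+1)/2-n\varepsilon}$. Call a cube of level $k\le J$ *broad* if it has $q_k$ separated children, each with $|S_{\tau_i}|\ge\mu$.

At level $k$ there are at most $L^{(n-1)(k+q)}\le K^{(n-1)\beta+nq\varepsilon}$ choices for the cube and these children. By (7) and Markov's inequality, a broad cube exists at level $k$ with probability at most $K^{\nu}$, where
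$$\begin{aligned}\nu&=(n-1)\beta+nq\varepsilon+q\big(n-(n-1)\beta\big)+\mathcal L-q(n+1-2n\varepsilon)\\&=-1-(q-1)\big(1+(n-1)\beta\big)+\mathcal L+3nq\varepsilon\\&\le-1-(1+c/2)r .\end{aligned}$$
The last step uses (5) and $q\le r/c$. Summing over the levels and the $2n$ parts, a broad cube exists with probability at most
$$2n(J+1)K^{-1}R^{-1-c/2}\le K^{-1}R^{-1-\eta}.$$

**Step 3: without broad cubes the sum is small.** Put $Q=(2r/c)^{n-1}\geq 4$. A cube that is not broad has at most $Q$ children $\tau'$ with $|S_{\tau'}|\ge\mu$. Otherwise these children would have more than $2q$ distinct projections to some axis, and taking every second projection would give $q$ separated children.

Let $m_k$ be the maximum of $|S_\tau|$ at level $k$. If no cube is broad, then
$$m_k\le Qm_{k+1}+L^{n-1}\mu\qquad(0\le k\le J).$$
We have $L^{n-1}\mu\ll K^{(n+1)/2-\varepsilon}$. Since $(J+1)\varepsilon=\frac12+\varepsilon$, (6) gives the same bound for $m_{J+1}$. Hence
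$$m_0\ll Q^{J+1}K^{(n+1)/2-\varepsilon}.$$
Now $r\le\log R\le K^{1/A}$. Taking $A\ge4n(J+1)/\varepsilon$ gives $Q^{J+1}\ll K^{\varepsilon/4}$. Thus $2n\,m_0\le K^{(n+1)/2-\eta}$ for large $K$. ∎

## 4. Chaining, and the proof of Theorem 2

From now on, implied constants in pointwise estimates may depend on the body $B$. Probabilities always refer to the unconditioned law (2).

### 4.1. Poisson summation

Put $\widehat F(\xi)=\int F(x)e(x\cdot\xi)\,dx$. We use the classical stationary phase formula for a body ([He]; see also [So, §1.2]). For $|\xi|\ge1$,
$$\widehat{1_B}(\xi)=b(\xi)\,e(h(\xi))+\overline{b(-\xi)}\,e(-h(-\xi)),$$
where $\partial^\alpha b(\xi)\ll_\alpha|\xi|^{-(n+1)/2-|\alpha|}$ and
$$b(\xi)=\frac{e(-(n+1)/8)}{2\pi}\,\omega_B\Big(\frac\xi{|\xi|}\Big)|\xi|^{-(n+1)/2}+O\big(|\xi|^{-(n+3)/2}\big). \tag{8}$$
Here $\omega_B(\theta)$ is the value of $\kappa^{-1/2}$ at the boundary point with outer normal $\theta$.

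Let $X$ run through the large powers of $2$, and put $\delta=X^{-(n-1)/2}$. Fix an even smooth $\varphi\ge0$ of integral $1$, supported in the unit ball. Let $\varphi_\delta=\delta^{-n}\varphi(\cdot/\delta)$. For $X/2\le R\le4X$, Poisson summation gives
$$\sum_{m\in\mathbb Z^n}(1_{RB}*\varphi_\delta)(m)=R^n\operatorname{vol}B+R^{(n-1)/2}\,T(R),$$
where
$$T(R)=\sum_{v\ne0}t_v(R),\qquad t_v(R)=2R^{(n+1)/2}\,\widehat\varphi(\delta v)\operatorname{Re}\big(b(Rv)\,e(Rh(v))\big).$$

For $X\le R\le2X$ put $R_\pm=R\pm\delta/\min_{S^{n-1}}h$. By convexity, $1_{R_-B}*\varphi_\delta\le1_{RB}\le1_{R_+B}*\varphi_\delta$. Therefore
$$R_-^{(n-1)/2}\big(T(R_-)-O(1)\big)\le E_B(R)\le R_+^{(n-1)/2}\big(T(R_+)+O(1)\big). \tag{9}$$

Let $K$ run through $1,2,4,\dots$. Fix a smooth $\psi$ supported in $\frac12\le|\xi|\le2$ with $\sum_K\psi(\xi/K)=1$ for $|\xi|\ge1$. For a deterministic set $W=W_X\subset\mathbb Z^n\setminus\{0\}$ put
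$$\Delta_K=\sup_{X/2\le R\le4X}\Big|\sum_{v\in W}\psi(v/K)\,t_v(R)\Big|.$$
For every $N$ we have the trivial bound
$$\Delta_K\ll_N K^{(n-1)/2}(1+\delta K)^{-N}. \tag{10}$$
Put $K_2=(X/2)^{4(n-1)/7}$. Since $4/7>1/2$, (10) gives $\sum_{K>K_2}\Delta_K\ll1$.

### 4.2. Reduction to finitely many sums

The next lemma removes both the continuous parameter $R$ and the random amplitude $b$.

**Lemma 7.** *Let $S_K^*$ be the maximum of*
$$\Big|\sum_{v\in V_K\cap W}e\Big(\frac{m\cdot v}{8K}\Big)\,e(R'h(v))\Big| \tag{11}$$
*over $R'\in K^{-1}\mathbb Z\cap[X/2,4X]$ and $m\in\mathbb Z^n$ with $|m|\le X^{\eta/(2n)}$. For $K\le K_2$, uniformly in $W$,*
$$\Delta_K\ll K^{-(n+1)/2}S_K^*+X^{-1}.$$

*Proof.* Given $R$, choose such an $R'$ with $|R-R'|\le1/K$. The sum defining $\Delta_K$ equals
$$2K^{-(n+1)/2}\operatorname{Re}\sum_{v\in V_K\cap W}\Psi(v/K)\,e(R'h(v)),$$
where
$$\Psi(\xi)=(RK)^{(n+1)/2}\,\psi(\xi)\,b(RK\xi)\,\widehat\varphi(\delta K\xi)\,e\big(K(R-R')h(\xi)\big).$$
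This function is supported in $\frac12\le|\xi|\le2$. Each of its derivatives is bounded uniformly in $R,K,X$. On $[-4,4]^n$ we may therefore write $\Psi(\xi)=\sum_mc_me(m\cdot\xi/8)$ with $c_m\ll_N(1+|m|)^{-N}$.

The terms with $|m|\le X^{\eta/(2n)}$ contribute $O(K^{-(n+1)/2}S_K^*)$. The others contribute $O(X^{-1})$, by the trivial bound $O(K^n)$ for (11). ∎

The maximum $S_K^*$ involves $O(KX^{1+\eta/2})$ sums, all with deterministic coefficients.

Let $K_1=K_1(X)\ge(\log4X)^A$ be such that, for large $X$, the last condition in (3) holds whenever $K\ge K_1$ and $X/2\le R\le4X$. By Proposition 4,
$$\mathbb P\big(S_K^*>K^{(n+1)/2-\eta}\text{ for some }K\in[K_1,K_2]\big)\ll X^{-\eta/2}\log X .$$
This is summable over powers of $2$. By Borel–Cantelli and Lemma 7, for almost every body and all large $X$,
$$\sum_{K\ge K_1}\Delta_K\ll1. \tag{12}$$

*Proof of Theorem 2.* Take $W=\mathbb Z^n\setminus\{0\}$. Then (9), (10) and (12) give $E_B(R)\ll(XK_1)^{(n-1)/2}$ for $X\le R\le2X$.

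For part 1, take $K_1=(4X)^{A/d}$. The argument of $\sigma$ in (3) is at most $d$, and $\sigma(d)$ is a positive constant.

For part 2, take $K_1=(\log4X)^A$. The argument of $\sigma$ is $O(\log X/\log\log X)$, so the value of $\sigma$ is $X^{-o(1)}$. ∎

## 5. Proof of Theorem 1

Put $\gamma=1/(10A+10)$ and assume $\sigma_\ell\gg\exp(-\ell^\gamma)$. Then (12) holds with $K_1=(\log4X)^A$. Let $\mathcal P(Y)$ be the set of primitive vectors $p\in\mathbb Z^n$ with $|p|\le Y$.

### 5.1. The low frequencies are almost independent

**Lemma 8.** *Fix $\varepsilon>0$ and let $Y=(\log X)^{A+1}$. For large $X$ and all $R\ge X^\varepsilon$, the law of $(Rh(p)\bmod1)_{p\in\mathcal P(Y)}$ is within $X^{-10}$ of Haar measure in total variation.*

*Proof.* The directions $\theta_p=p/|p|$ are $Y^{-2}$-separated. Given a nonzero integer vector $k=(k_p)$, choose $p_0$ maximizing $|k_p||p|$. Use the test function
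$$H(\theta)=\Big(\frac{1+\theta\cdot\theta_{p_0}}2\Big)^d,\qquad d=\lfloor Y^5\rfloor .$$
It equals $1$ at $\theta_{p_0}$ and lies in $[0,e^{-Y/8}]$ at every other $\theta_p$. There are $O(Y^n)$ directions, so $|\sum k_pH(p)|\ge\frac12\|k\|_\infty$.

Also $\sigma(d)\gg\exp(-\sqrt{\log X})$. By Lemma 3, the $k$-th Fourier coefficient of the law has modulus at most $\exp(-X^\varepsilon\|k\|_1)$. The sum of these bounds over $k\ne0$ is at most
$$(1+3e^{-X^\varepsilon})^{|\mathcal P(Y)|}-1\le X^{-10}.\qquad∎$$

### 5.2. Approximation by a short sum

Put $K_0=(\log X)^{1/n}$. Fix a positive integer $M$ and let $\mathcal P=\mathcal P(MK_0)$. For $\omega\in C(S^{n-1})$ and $\phi\in(\mathbb R/\mathbb Z)^{\mathcal P}$ define
$$Z_\omega(\phi)=K_0^{-(n-1)/2}\sum_{p\in\mathcal P}\omega(\theta_p)\,|p|^{-(n+1)/2}f(\phi_p).$$
Write $Z_\omega(Rh)$ for its value at $\phi_p=Rh(p)$. We have $Z_\omega\ll_M\|\omega\|_\infty$ and
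$$|Z_\omega(\phi)-Z_{\omega'}(\phi')|\ll_M\|\omega-\omega'\|_\infty+\|\omega\|_\infty\max_p|f(\phi_p)-f(\phi'_p)|. \tag{13}$$
Note that $f$ is uniformly continuous.

**Lemma 9.** *For almost every body, uniformly for $X\le R\le2X$ as $X\to\infty$,*
$$\frac{E_B(R)}{R^{(n-1)/2}(\log R)^{(n-1)/(2n)}}=Z_{\omega_B}(Rh)+O(M^{-1/4})+o(1).$$
*The constant in the $O$-term does not depend on $M$.*

*Proof.* Let $W$ consist of the nonzero integer vectors that are not multiples of an element of $\mathcal P$. Then $\Delta_K=0$ unless $2K>MK_0$.

Let $MK_0/2<K<K_1$. Grouping the terms by rays, the sum in (11) has the form
$$\sum_{p\text{ primitive},\ MK_0<|p|\le2K}G_p(R'h(p)).$$
Each $G_p$ is a deterministic trigonometric polynomial of mean zero with $|G_p|\le2K/|p|$. Moreover,
$$\sum_p\Big(\frac{2K}{|p|}\Big)^2\le\sum_{|p|>K_0}\Big(\frac{2K}{|p|}\Big)^{n+1/2}\ll K^n(K/K_0)^{1/2}.$$
By Lemma 8 and Hoeffding's inequality, the sum is $O_n\big(K^{n/2}(K/K_0)^{1/4}(\log X)^{1/2}\big)$ outside an event of probability $O(X^{-10})$.

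Take a union bound over $R',m,K$, and apply Borel–Cantelli and Lemma 7. For all large $X$ and all $K$ in this range,
$$\Delta_K\ll K_0^{(n-1)/2}(K_0/K)^{1/4}+X^{-1}.$$
Together with (12), this gives
$$\sum_{v\in W}t_v(R)\ll M^{-1/4}K_0^{(n-1)/2}+1\qquad(X/2\le R\le4X).$$

For each fixed $j$, we have $\widehat\varphi(\delta jp)\to1$ uniformly in $p\in\mathcal P$. By (8) and dominated convergence in $j$,
$$\sum_{j\ge1}t_{jp}(R)=\omega_B(\theta_p)\,|p|^{-(n+1)/2}\big(f(Rh(p))+o(1)\big),$$
uniformly in $p\in\mathcal P$ and $R$. Therefore
$$K_0^{-(n-1)/2}\,T(R)=Z_{\omega_B}(Rh)+O(M^{-1/4})+o(1).$$
Insert this in (9). By (13), replacing $R_\pm$ by $R$ changes $Z_{\omega_B}$ by $o(1)$. ∎

### 5.3. The maximum of the short sum

For a nowhere vanishing $\omega\in C(S^{n-1})$ put
$$\Gamma_M(t)=\frac1{\zeta(n)}\int_{|x|\le M}\Gamma\big(t\,\omega(x/|x|)\,|x|^{-(n+1)/2}\big)\,dx,\qquad y_M(\omega)=\inf_{t>0}\frac{1+\Gamma_M(t)}t .$$
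The derivative of $\Gamma$ is bounded and $(n+1)/2<n$. So $\Gamma_M$ is finite, convex and differentiable on $\mathbb R$. It vanishes at $0$ and is positive elsewhere. In particular $y_M(\omega)\ge\min(1,\Gamma_M(1))>0$.

**Lemma 10.** *Almost surely, for all nowhere vanishing $\omega\in C(S^{n-1})$ simultaneously,*
$$\lim_{X\to\infty}\ \max_{X\le R\le2X}Z_\omega(Rh)=y_M(\omega).$$

*Proof.* By (13) the maxima are Lipschitz in $\omega$, uniformly in $X$. The function $y_M$ is also Lipschitz, because $\Gamma$ is. By separability it suffices to treat one deterministic $\omega$. Write $Z=Z_\omega$ and $y_M=y_M(\omega)$.

Let $\phi$ be Haar distributed. Since $\log X=K_0^n$,
$$\frac{\log\mathbb E\,X^{tZ(\phi)}}{\log X}=K_0^{-n}\sum_{p\in\mathcal P}\Gamma\big(t\,\omega(\theta_p)\,|p/K_0|^{-(n+1)/2}\big)\longrightarrow\Gamma_M(t). \tag{14}$$
This is a Riemann sum over primitive vectors, which have density $1/\zeta(n)$. The singularity is harmless, since the terms with $|p|\le sK_0$ contribute $O(s^{(n-1)/2})$.

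*Upper bound.* Let $y>y_M$. Choose $t>0$ with $ty-\Gamma_M(t)>1$. By (14) and Markov's inequality, $\mathbb P(Z(\phi)>y)\le X^{-1-\varepsilon}$ for some $\varepsilon>0$ and all large $X$.

Take a grid of spacing $1/\log X$ in $[X,2X]$. By Lemma 8 and Borel–Cantelli, almost surely $Z(Rh)\le y$ at every grid point for all large $X$. Between grid points each phase moves by $O(MK_0/\log X)=o(1)$. So (13) gives $\max_RZ(Rh)\le y+o(1)$.

*Lower bound.* Let $0<y<y_M$, and put $\Gamma_M^*(z)=\sup_{t\in\mathbb R}(tz-\Gamma_M(t))$. The limit in (14) is finite and differentiable on $\mathbb R$. The Gärtner–Ellis theorem [DZ, Theorem 2.3.6] therefore gives
$$\liminf_{X\to\infty}\frac{\log\mathbb P(Z(\phi)>y)}{\log X}\ge-\inf_{z>y}\Gamma_M^*(z).$$
We have $\Gamma_M^*(0)=0$ and $\Gamma_M^*(y_M)\le1$. By convexity, $\Gamma_M^*(z)<1$ for $0<z<y_M$. Hence, for some $\varepsilon\in(0,\frac13)$ and all large $X$,
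$$\mathbb P(Z(\phi)>y)\ge X^{-1+3\varepsilon}. \tag{15}$$

Put $N=\lceil X^{1-\varepsilon}\rceil$ and $R_j=(N+j)X^\varepsilon$ for $1\le j\le X^{1-2\varepsilon}$. These radii lie in $[X,2X]$. Apply Lemma 8 with $R=X^\varepsilon$. At a cost of $X^{-10}$ in probability, we may replace the whole family $(R_jh)_j$ by $((N+j)\phi)_j$.

Realize $\phi$ as $\phi'+\phi''/N$, where $\phi'$ and $\phi''$ are independent and uniform on $[0,1)^{\mathcal P}$. Then $\chi=N\phi'+\phi''$ is Haar distributed modulo $1$ and independent of $\phi'$. In each coordinate,
$$(N+j)\phi=\chi+j\phi'+O(X^{-\varepsilon}).$$
The points $\chi+j\phi'$ are Haar distributed and pairwise independent. Indeed, for $j\ne j'$ the map $(\chi,\phi')\mapsto(\chi+j\phi',\chi+j'\phi')$ is a surjective endomorphism of a torus.

By (15) and Chebyshev's inequality, some $j$ satisfies $Z(\chi+j\phi')>y$, except with probability $O(X^{-\varepsilon})$. By (13) and Borel–Cantelli, almost surely $\max_RZ(Rh)\ge y-o(1)$. ∎

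### 5.4. Conclusion

Apply Lemmas 9 and 10 for every positive integer $M$, with $\omega=\pm\omega_B$. For almost every body, the limit superior in Theorem 1 equals $y_M(\omega)+O(M^{-1/4})$ for every $M$. It remains to let $M\to\infty$.

The Gauss map has Jacobian $\kappa$. So, with $d\theta$ denoting surface measure,
$$\int_{S^{n-1}}\omega_B^{2n/(n+1)}\,d\theta=\operatorname{as}(B).$$
Polar coordinates and a radial rescaling now show that, for $t>0$,
$$\Gamma_M(t)\uparrow D\,t^{2n/(n+1)},\qquad D=\frac{I_n^\pm\operatorname{as}(B)}{\zeta(n)}.$$
By calculus,
$$y_\infty:=\inf_{t>0}\frac{1+Dt^{2n/(n+1)}}t=\frac{2n}{n-1}\Big(\frac{n-1}{n+1}D\Big)^{\frac{n+1}{2n}}.$$

Clearly $y_M\le y_\infty$. Choose $t_1$ so that $\Gamma_M(t_1)/t_1>y_\infty$ for all large $M$. Since $\Gamma_M(t)/t$ is nondecreasing, the infimum defining $y_M$ may then be restricted to $[1/y_\infty,t_1]$. On this interval the convergence is uniform, by Dini's theorem. Thus $y_M\to y_\infty$, which proves Theorem 1. ∎

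## References

[BK] C. Bellotti and B. Kerr, *On the Gauss sphere problem*, arXiv:2610.29636.

[Bl] P. Bleher, *On the distribution of the number of lattice points inside a family of convex ovals*, Duke Math. J. 67 (1992).

[BG] J. Bourgain and L. Guth, *Bounds on oscillatory integral operators based on multilinear estimates*, Geom. Funct. Anal. 21 (2011).

[CGZZ] X. Cen, X. Gao, C. Zhang and J. Zhang, *A new bound for the Gauss circle problem*, arXiv:2610.21730.

[DZ] A. Dembo and O. Zeitouni, *Large Deviations Techniques and Applications*, 2nd ed., Springer, 1998.

[Gu] J. Guo, *On lattice points in large convex bodies*, Acta Arith. 151 (2012).

[He] C. S. Herz, *Fourier transforms related to convex sets*, Ann. of Math. 75 (1962).

[Ho] S. Holmin, *The number of points from a random lattice that lie inside a ball*, arXiv:1311.2865.

[Hu] M. N. Huxley, *Exponential sums and lattice points III*, Proc. London Math. Soc. 87 (2003).

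[IKKN] A. Ivić, E. Krätzel, M. Kühleitner and W. G. Nowak, *Lattice points in large regions and related arithmetic functions*, arXiv:math/0410522.

[ISS] A. Iosevich, E. Sawyer and A. Seeger, *Mean lattice point discrepancy bounds, II: Convex domains in the plane*, arXiv:math/0501113.

[Kel] D. Kelmer, *On the mean square of the remainder for the Euclidean lattice point counting problem*, arXiv:1512.06012.

[KS] S. Kim and M. Skenderi, *Higher-rank pointwise discrepancy bounds and logarithm laws for generic lattices*, Acta Arith. 205 (2022), 227–249.

[La] Y. Lamzouri, *On the distribution of the error terms in the divisor and circle problems*, arXiv:2410.03652.

[N1] W. G. Nowak, *An Ω-estimate for the lattice rest of a convex planar domain*, Proc. Roy. Soc. Edinburgh Sect. A 100 (1985).

[N2] W. G. Nowak, *On the lattice rest of a convex body in $\mathbb R^s$, III*, Czechoslovak Math. J. 41 (1991), 359–367, and parts I and II cited there.

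[Schl] S. Schlie, *On the randomized lattice-point count problem*, arXiv:2611.16769.

[Schm] W. M. Schmidt, *A metrical theorem in geometry of numbers*, Trans. Amer. Math. Soc. 95 (1960), 516–529.

[So] C. D. Sogge, *Fourier Integrals in Classical Analysis*, Cambridge University Press, 1993.

[SS] A. Strömbergsson and A. Södergren, *On the generalized circle problem for a random lattice in large dimension*, arXiv:1611.06332.
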